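\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{tikz-cd}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}
\usepackage[capitalise]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\defemph}[1]{\textbf{#1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\hyp}{\mathrm{hyp}}
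\newcommand{\const}[1]{\underline{#1}}
\DeclareMathOperator*{\colim}{colim}

\title[Whitehead's principle for spectra]{Whitehead's principle for spectra does not imply Whitehead's principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We construct an $\infty$-topos in which every spectrum is the limit of its Postnikov tower, and which nevertheless contains non-trivial higher groups whose homotopy $n$-groups all vanish. It can be taken to be the $\infty$-topos of sheaves on a compact metrizable space. Alternatively, it can be taken to have the same truncated objects and the same spectra as the $\infty$-topos of spaces. Hence homotopy type theory with excluded middle, choice, and Whitehead's principle for spectra does not prove Whitehead's principle.
  The compact space is infinite-dimensional and has stable cohomotopy dimension two. As an application to dimension theory, we show that it is weakly infinite-dimensional but does not have property~C.
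\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In homotopy type theory~\citep{hottbook}, a higher group is given by a pointed connected type, and its commutativity is measured by the number of further deloopings~\citep{BDR}. The homotopy $n$-groups of \citet{BR} record a pointed type in windows of $n$ consecutive dimensions, and a fiber sequence gives an $n$-exact sequence of them for every finite $n$. One would like to return from finite $n$ to $n=\infty$: to conclude that a group with trivial homotopy $n$-groups is trivial, or that a complex which is $n$-exact for all $n$ is a fiber sequence. Either conclusion is equivalent to \emph{Whitehead's principle}, the statement that $\infty$-connected types are contractible. The type theory has models in all $\infty$-toposes~\citep{shulman}, and the principle holds only in the hypercomplete ones.

In the standard counterexamples, stable homotopy theory recovers something that the windows miss. Parametrized spectra, sheaves on the Hilbert cube, and sheaves on the site of finite $\ZZ_p$-sets all contain a non-zero $\infty$-connected \emph{spectrum}; for the last two see \citet[6.5.4.8]{HTT} and \citet[Sec.~4]{CM}. This raises the question whether a failure of Whitehead's principle is always visible in the stable groups, that is, the infinitely deloopable ones. If it were, then hypercompleteness could always be decided in the stable setting, where exact sequences and descent spectral sequences are available.

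We show that the answer is no. Our main result, \cref{thm:main}, gives a compact metrizable space $X$ on which every sheaf of spectra is the limit of its Postnikov tower, although $\Sh(X)$ is not hypercomplete. The failure is extensive: the homotopy category of $2$-connected finite complexes with finite homotopy groups embeds faithfully into that of pointed $\infty$-connected sheaves on $X$. In \cref{thm:point} we deduce that there is an $\infty$-topos, different from the $\infty$-topos of spaces, that has the same truncated objects and the same spectra.

The space $X$ also answers two questions in dimension theory. It has infinite covering dimension and stable cohomotopy dimension two, so these two dimensions can differ. And it is weakly infinite-dimensional without having property~C (\cref{thm:dimension}). Whether such a compact space exists is a problem going back to \citet{AG}; see \citet{Pol} and \citet{Fedorchuk}.

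The key observation is that two known things fit together. \citet{DW} showed how to use Miller's solution of the Sullivan conjecture to build infinite-dimensional compact spaces of finite cohomological dimension. \citet{McGibbon} showed that Miller's theorem applies to infinite loop spaces as well as to Eilenberg--Mac~Lane spaces. We can therefore run the construction with $QS^n=\Omega^\infty\Sigma^\infty S^n$ in place of $K(\ZZ,n)$. This removes all high-dimensional stable information and keeps the unstable information.

Our arguments concern models, and they take place in ordinary classical mathematics. We use the theory of $\infty$-toposes as developed by \citet{HTT}.

\subsection{Outline}
\Cref{sec:notation} fixes terminology and lists the facts about sheaves that we need. In \cref{sec:miller} we recall why $QS^n$ has no essential maps to certain finite complexes, and in \cref{sec:compactum} we construct $X$. \Cref{sec:sheaves} studies sheaves on spaces of finite stable dimension. The main results are proved in \cref{sec:main}, and the application to dimension theory in \cref{sec:dimension}. We compare with earlier work in \cref{sec:related}.

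\section{Basic definitions and notation}\label{sec:notation}

We write $\cS$ for the $\infty$-category of spaces and $\Sp$ for that of spectra. A map is \defemph{$n$-connected} if its fibers are, and \defemph{$\infty$-connected} if it is $n$-connected for all $n$. Every $\infty$-topos $\cE$ has a \defemph{hypercompletion} $L:\cE\to\cE^\hyp$, a left exact reflection that inverts exactly the $\infty$-connected maps~\citep[Sec.~6.5.2]{HTT}. We call $\cE$ \defemph{hypercomplete} if $L$ is an equivalence.

A \defemph{spectrum} in $\cE$ is a sequence of pointed objects $F_i$ with equivalences $F_i\simeq\Omega F_{i+1}$. Spectra form a stable $\infty$-category $\Sp(\cE)$. A spectrum is \defemph{$n$-connective} if its homotopy sheaves vanish in degrees less than $n$, and \defemph{connective} if it is $0$-connective. It is \defemph{$\infty$-connected} if all its homotopy sheaves vanish, or equivalently if all $F_i$ are $\infty$-connected.

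\begin{definition}
  An $\infty$-topos $\cE$ satisfies the \defemph{stable Whitehead principle} if, for every object $E$, every $\infty$-connected spectrum in $\cE_{/E}$ is zero.
\end{definition}

The slices are included so that this is the interpretation of the corresponding statement of type theory.

A \defemph{compactum} is a compact metrizable space. For a CW complex $K$, we write $[X,K]$ for the set of free homotopy classes, and $\const K$ for the constant sheaf. For a sheaf $F$ on $X$ and a subspace $A$, we write $\Gamma(A;F)$ for the global sections of the restriction of $F$ to $A$. We use the following standard facts about a compactum $X$.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If $X$ is the limit of a directed inverse system of compacta $X_i$, then $[X,K]=\colim_i[X_i,K]$. If $A\subseteq X$ is closed, then $\Map(X,K)\to\Map(A,K)$ is a Serre fibration, by Borsuk's homotopy extension theorem. See \citet{MS}.
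\item\label{F2} There is a natural bijection $\pi_0\Gamma(X;\const K)\cong[X,K]$ \citep[Thm.~7.1.0.1]{HTT}.
\item\label{F3} The functor $\Gamma(X;-)$ preserves filtered colimits. For a fixed sheaf $F$, the functor $A\mapsto\Gamma(A;F)$ on closed subsets takes binary unions to pullbacks and directed intersections to colimits \citep[Sec.~7.3.4]{HTT}.
\item\label{F4} The connective sheaves of spectra are generated under colimits and extensions by the sheaves $\Sigma^\infty_+U$, for $U\subseteq X$ open \citep[Prop.~1.3.2.7 and its proof]{SAG}. If $i:A\to X$ is the closed complement of $U$, then $\Sigma^\infty_+U$ is the fiber of $\const\sphere\to i_*i^*\const\sphere$, where $\sphere$ is the sphere spectrum.
\end{enumerate}

We fix a countable simplicial complex of the homotopy type of $\colim_k\Omega^kS^{n+k}$, and denote it by $QS^n$.

\begin{definition}
  Let $d\ge1$. A compactum $X$ has \defemph{stable dimension at most $d$} if, for all $n\ge d$, every map from a closed subset of $X$ to $QS^n$ extends over $X$.
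\end{definition}

This property passes to closed subsets. The next lemma identifies it with the usual notion of stable cohomotopy dimension.

\begin{lemma}\label{lem:vanishing}
  Suppose $X$ has stable dimension at most $d$, and let $n>d$. Then $[X,QS^n]=0$, and every pointed map $X/A\to QS^n$ with $A$ closed is null-homotopic as a pointed map.
\end{lemma}

\begin{proof}
  Write $h^n(A)=[A,QS^n]$. For closed sets $A,B\subseteq X$, \ref{F1} gives an exact sequence
  \[
    h^{n-1}(A)\oplus h^{n-1}(B)\to h^{n-1}(A\cap B)\to h^n(A\cup B)\to h^n(A)\oplus h^n(B).
  \]
  The first map is surjective by hypothesis, so the last is injective. By induction, a class in $h^n(X)$ vanishes if it vanishes on each member of a finite closed cover. Since $QS^n$ is connected, every class vanishes on a neighborhood of each point. Hence $h^n(X)=0$. The second claim follows from the exact sequence
  \[
    h^{n-1}(X)\to h^{n-1}(A)\to [X/A,QS^n]_*\to h^n(X).\qedhere
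  \]
\end{proof}

\section{Maps from infinite loop spaces to finite complexes}\label{sec:miller}

\begin{definition}
  A \defemph{torsion complex} is a simply connected finite complex whose homotopy groups are all finite.
\end{definition}

By Serre's theorem, the Moore spaces $S^m\cup_p e^{m+1}$ with $m\ge2$ and $p$ prime are torsion complexes. So there are non-contractible torsion complexes of arbitrarily high connectivity.

We use two classical theorems. The first says that if $\pi$ is a locally finite group and $Y$ is a connected finite-dimensional complex, then the pointed mapping space $\Map_*(B\pi,Y)$ is weakly contractible~\citep[Thm.~A]{Miller}. The second says that there is an integral homology isomorphism from $B\Sigma_\infty$ to the base component $Q_0S^0$ of $QS^0$~\citep{BP}. The following consequence is a special case of the theorem of \citet{McGibbon}. We include the short proof.

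\begin{proposition}\label{prop:miller}
  If $Y$ is a torsion complex and $n\ge2$, then the inclusion of constant maps $Y\to\Map(QS^n,Y)$ is a weak equivalence.
\end{proposition}

\begin{proof}
  Call a connected space $K$ \emph{negligible} if $Y\to\Map(K,Y)$ is a weak equivalence. Suppose $F\to E\to B$ is a fiber sequence of connected spaces with $F$ negligible. Then $\Map(E,Y)$ is the limit over $b\in B$ of the spaces $\Map(F_b,Y)\simeq Y$, so it is equivalent to $\Map(B,Y)$. Thus $E$ is negligible if and only if $B$ is. In particular, a simply connected space is negligible if its loop space is.

  By Miller's theorem, $B\Sigma_\infty$ and $K(\QQ/\ZZ,1)$ are negligible. Since $Y$ is simply connected, $\Map(-,Y)$ inverts homology isomorphisms, so $Q_0S^0$ is negligible. This is the double loop space of the $2$-connected cover $QS^2\langle2\rangle$, which is therefore negligible too.

  The reduced cohomology of $K(\QQ,2)$ with finite coefficients vanishes, so the Postnikov tower of $Y$ shows that $K(\QQ,2)$ is negligible. The fiber sequences
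  \[
    K(\QQ/\ZZ,1)\to K(\ZZ,2)\to K(\QQ,2),\qquad
    QS^2\langle2\rangle\to QS^2\to K(\ZZ,2)
  \]
  now show that $K(\ZZ,2)$ and $QS^2$ are negligible. The claim follows by induction from $\Omega QS^{n+1}\simeq QS^n$.
\end{proof}

\section{A compactum of stable dimension two}\label{sec:compactum}

We build $X$ as an inverse limit of compact polyhedra, solving one extension problem at each step. The method is that of \citet{Dra88}, \citet{DW} and \citet{Levin}.

\begin{definition}
  A \defemph{distinguished pair} on a space $P$ is a pair of non-homotopic maps $u,v:P\to Y$ to a torsion complex. A map $p:P'\to P$ \defemph{preserves} the pair if $up$ and $vp$ are not homotopic.
\end{definition}

\begin{lemma}\label{lem:step}
  Let $P$ be a compact polyhedron with finitely many distinguished pairs. Let $A\subseteq P$ be a compact subpolyhedron, and let $g:A\to QS^n$ be a piecewise linear map, with $n\ge2$. Then there are a compact polyhedron $P'$, a piecewise linear map $p:P'\to P$ preserving the given pairs, and a map $\bar g:P'\to QS^n$ that agrees with $gp$ on the preimage of the interior of $A$ in $P$.
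\end{lemma}

\begin{proof}
  Write $QS^n$ as an increasing union of finite subcomplexes $K_j$, each containing $g(A)$. Let $B$ be the closure of $P\setminus A$, and consider the compact polyhedra
  \[
    P_j=\{(x,g(x))\mid x\in A\}\cup(B\times K_j)\subseteq P\times K_j.
  \]
  Let $p$ and $\bar g$ be the two projections. The interior of $A$ is $P\setminus B$, and over it we have $\bar g=gp$. It remains to choose $j$.

  The two pieces of $P_j$ meet in the graph of $g$ over $A\cap B$. So for a torsion complex $Y$ we have, with all limits taken in $\cS$,
  \[
    \lim_j\Map(P_j,Y)\simeq\Map(A,Y)\times_{\Map(A\cap B,Y)}\Map(B\times QS^n,Y).
  \]
  By \cref{prop:miller}, the projection induces $\Map(B,Y)\simeq\Map(B\times QS^n,Y)$, compatibly with the maps to $\Map(A\cap B,Y)$. Hence $p$ induces an equivalence
  \[
    \Map(P,Y)\simeq\lim_j\Map(P_j,Y).
  \]
  Since $P_j$ is a finite complex and $Y$ has finite homotopy groups, the fundamental groups of $\Map(P_j,Y)$ are finite at every base point. The $\lim^1$ terms in the Milnor sequence therefore vanish, and $[P,Y]\to\lim_j[P_j,Y]$ is injective.

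  Thus each distinguished pair is preserved by $P_j\to P$ for some $j$, and then for all larger $j$. There are finitely many pairs, so we can take $P'=P_j$ with $j$ large.
\end{proof}

\begin{proposition}\label{prop:compactum}
  There is a compactum $X$ of stable dimension at most $2$ such that every distinguished pair on a compact polyhedron $P$ is preserved by some map $X\to P$.
\end{proposition}

\begin{proof}
  Up to homotopy equivalence of the spaces and homotopy of the maps, there are countably many distinguished pairs on compact polyhedra. List them as $u_i,v_i:R_i\to Y_i$ for $i\ge0$. We construct a sequence of non-empty compact polyhedra and piecewise linear maps
  \[
    X_0\leftarrow X_1\leftarrow X_2\leftarrow\cdots,
  \]
  with finitely many distinguished pairs recorded on each $X_i$. We start with a point and no pairs.

  Once $X_i$ is constructed, fix a triangulation of it. A \emph{problem on $X_i$} consists of an integer $n\ge2$, a subcomplex $N$ of an iterated barycentric subdivision of $X_i$, and a homotopy class of maps $g:N\to QS^n$, for which we choose a piecewise linear representative. There are countably many problems on $X_i$. By diagonal enumeration, we can assign a problem to each step so that every problem on $X_i$ is assigned to some step $j\ge i$.

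  At step $j$, form $P=X_j\times R_j$. Record on $P$ the pullbacks of the pairs on $X_j$ and the pullback of $(u_j,v_j)$. These are distinguished, because both projections have sections. Pull the assigned problem back to a subpolyhedron of $P$ and apply \cref{lem:step}. Let $X_{j+1}$ be the resulting polyhedron, and record on it the pullbacks of the pairs on $P$.

  Let $X=\lim_iX_i$, with projections $p_i$. By \ref{F1}, the composite $X\to X_{j+1}\to R_j$ preserves $(u_j,v_j)$.

  Finally, let $A\subseteq X$ be closed and let $f:A\to QS^n$, with $n\ge2$. Consider the pairs $(i,N)$ in which $N$ is a subcomplex of an iterated barycentric subdivision of $X_i$ containing $p_i(A)$ in its interior. These $N$ form a directed inverse system with limit $A$. By \ref{F1}, there is a problem $g:N\to QS^n$ on some $X_i$, with $N$ in this system, such that $f\simeq gp_i|_A$. If this problem was assigned to step $j$, then the map $\bar g:X_{j+1}\to QS^n$ obtained there satisfies $\bar gp_{j+1}=gp_i$ on $A$. So $f$ extends over $X$ up to homotopy, and hence extends by \ref{F1}.
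\end{proof}

\section{Sheaves on a compactum of finite stable dimension}\label{sec:sheaves}

In this section $X$ is any compactum of stable dimension at most $d$. The hypothesis concerns only the sphere spectrum, but it controls all sheaves of spectra.

\begin{proposition}\label{prop:bound}
  If $F$ is a connective sheaf of spectra on $X$, then $\Gamma(X;F)$ is $(-d)$-connective. If $F$ is a connective sheaf of spectra on an open set $U\subseteq X$, then $\Gamma(U;F)$ is $(-d-1)$-connective.
\end{proposition}

\begin{proof}
  On spectra, $\Gamma(X;-)$ is exact and preserves filtered colimits by \ref{F3}, so it preserves all colimits. The sheaves with $(-d)$-connective global sections are therefore closed under colimits and extensions. By \ref{F4}, it suffices to show that the fiber of $\Gamma(X;\const\sphere)\to\Gamma(A;\const\sphere)$ is $(-d)$-connective for every closed set $A$. By \ref{F2} we have $\pi_{-n}\Gamma(A;\const\sphere)=[A,QS^n]$ for $n\ge1$. Restriction from $X$ to $A$ is surjective on these groups for $n\ge d$, and $[X,QS^n]=0$ for $n>d$ by \cref{lem:vanishing}. The long exact sequence gives the first claim.

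  For the second, write $U$ as a union of compacta $Z_m$, each contained in the interior of the next. Then $\Gamma(U;F)=\lim_m\Gamma(Z_m;F)$. The first claim applies to each $Z_m$, and a sequential limit lowers connectivity by at most one.
\end{proof}

\begin{corollary}\label{cor:stable}
  Every sheaf of spectra on an open subset of $X$ is the limit of its Postnikov tower, and $\Sh(X)$ satisfies the stable Whitehead principle.
\end{corollary}

\begin{proof}
  The fiber of $F\to\tau_{\le n}F$ is $(n+1)$-connective, so its sections over any open set are $(n-d)$-connective. The limit of these fibers is thus zero, and $F\simeq\lim_n\tau_{\le n}F$. In particular $F=0$ if $F$ is $\infty$-connected.

  Every object $E$ of $\Sh(X)$ is covered by maps $U\to E$ from open sets, and pullback along these maps is jointly conservative. An $\infty$-connected spectrum over $E$ pulls back to zero on each $U$, so it is zero.
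\end{proof}

For sheaves of spaces we get less: the limit of the Postnikov tower has the right stalks, but it need not be the original sheaf. For a pointed space $Y$, put
\[
  \widehat Y=\lim_n\tau_{\le n}\const Y,
\]
and let $G(Y)$ be the fiber of $\const Y\to\widehat Y$ over the base point. This is functorial in $Y$.

\begin{proposition}\label{prop:unstable}
  If $Y$ is $d$-connected, then $G(Y)$ is $\infty$-connected and the space $\Gamma(X;\widehat Y)$ is connected.
\end{proposition}

\begin{proof}
  The sheaf $Y_n=\tau_{\le n}\const Y$ is constant on $\tau_{\le n}Y$, and $Y_d$ is terminal. Since $Y$ is simply connected, for $n>d$ there is a pullback square
  \[
    \begin{tikzcd}
      Y_n \ar[r]\ar[d] & 1 \ar[d]\\
      Y_{n-1}\ar[r] & \const{K(\pi_nY,n+1)}.
    \end{tikzcd}
  \]
  Apply \cref{prop:bound} to the constant sheaf on the Eilenberg--Mac~Lane spectrum of $\pi_nY$. It shows that the space of sections of the lower right corner is $(n-d)$-connected over $X$, and $(n-d-1)$-connected over any open set $U$.

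  Over $X$, the maps $\Gamma(X;Y_n)\to\Gamma(X;Y_{n-1})$ therefore have connected fibers for all $n>d$. So this is a tower of connected spaces whose maps are surjective on $\pi_1$. Its limit $\Gamma(X;\widehat Y)$ is connected.

  Over $U$, the map $\Gamma(U;Y_n)\to\Gamma(U;Y_{n-1})$ is $(n-d-2)$-connected. Hence, for large $n$, the map $\Gamma(U;\widehat Y)\to\Gamma(U;Y_n)$ is $(n-d-2)$-connected as well. Passing to the colimit over the neighborhoods of a point $x$, the same holds for the second map in
  \[
    Y\to\widehat Y_x\to\tau_{\le n}Y.
  \]
  The composite is $n$-connected and $n$ is arbitrary, so $Y\to\widehat Y_x$ is an equivalence. Thus all stalks of $G(Y)$ are contractible. Since homotopy sheaves are detected on stalks, $G(Y)$ is $\infty$-connected.
\end{proof}

\section{The stable and the unstable Whitehead principle}\label{sec:main}

We can now put the pieces together.

\begin{theorem}\label{thm:main}
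  There is a compactum $X$ with the following properties.
  \begin{enumerate}[label=\textup{(\arabic*)}]
  \item Every sheaf of spectra on $X$ is the limit of its Postnikov tower, and $\Sh(X)$ satisfies the stable Whitehead principle.
  \item There is a faithful functor $G$ from the pointed homotopy category of $2$-connected torsion complexes to the homotopy category of pointed $\infty$-connected sheaves on $X$. If $Y$ is not contractible, then $\Gamma(X;G(Y))$ is not connected.
  \end{enumerate}
  In particular, $\Sh(X)$ is not hypercomplete.
\end{theorem}

\begin{proof}
  Take $X$ as in \cref{prop:compactum}. Then (1) is \cref{cor:stable}, and $G(Y)$ is $\infty$-connected by \cref{prop:unstable}.

  Let $u,v:Y\to Y'$ be pointed maps of $2$-connected torsion complexes that are not homotopic as pointed maps. As $Y'$ is simply connected, they are not freely homotopic either. So there is a map $p:X\to Y$ with $up\not\simeq vp$. By \ref{F2}, we can regard $p$ as a global section of $\const Y$. Since $\Gamma(X;\widehat Y)$ is connected, $p$ lifts to a global section $s$ of $G(Y)$. The sections $G(u)s$ and $G(v)s$ have images $up$ and $vp$ in $[X,Y']$, so they are not homotopic. Hence $G(u)\not\simeq G(v)$.

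  If $Y$ is not contractible, take for $u$ the identity and for $v$ the constant map. Then $G(u)s$ and $G(v)s$ lie in different components of $\Gamma(X;G(Y))$.
\end{proof}

Recall that a $k$-symmetric $\infty$-group is given by a pointed $(k-1)$-connected object, its $k$-fold delooping.

\begin{corollary}
  For every finite $k\ge1$, there is a non-trivial $k$-symmetric $\infty$-group in $\Sh(X)$ whose homotopy $n$-groups vanish for all finite $n$, and such that all iterated loop objects of its $k$-fold delooping have zero suspension spectrum. There is no non-trivial stable $\infty$-group in $\Sh(X)$ whose homotopy groups vanish.
\end{corollary}

\begin{proof}
  Take $G(Y)$, with $Y$ not contractible, as the $k$-fold delooping. Each $\Omega^jG(Y)$ is $\infty$-connected, and it is non-trivial because a pointed connected object with trivial loop object is trivial. Hypercompletion commutes with $\Sigma^\infty$, so $\Sigma^\infty\Omega^jG(Y)$ is $\infty$-connected, hence zero. The last claim is the stable Whitehead principle.
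\end{proof}

The role of the topology of $X$ can be removed by collapsing the hypercomplete part of $\Sh(X)$ to a point.

\begin{theorem}\label{thm:point}
  There is an $\infty$-topos $\cT$ that is not hypercomplete, whose hypercompletion is a functor $\pi:\cT\to\cS$, and for which $\pi$ induces equivalences
  \[
    \Sp(\cT_{/T})\simeq\Sp(\cS_{/\pi T})
  \]
  for all objects $T$. In particular, $\cT$ has the same truncated objects as $\cS$, and $\Sp(\cT)\simeq\Sp$.
\end{theorem}

\begin{proof}
  Let $\cE=\Sh(X)$, and form the pullback of $\infty$-categories
  \[
    \begin{tikzcd}
      \cT\ar[r]\ar[d,"\pi"'] & \cE\ar[d,"L"]\\
      \cS\ar[r,"B\mapsto L\const B"'] & \cE^\hyp.
    \end{tikzcd}
  \]
  The functors into $\cE^\hyp$ preserve colimits and finite limits. Hence $\cT$ is an $\infty$-topos, with colimits and finite limits computed componentwise~\citep[Prop.~6.3.2.3]{HTT}. An object is a pair $(B,E)$ with an equivalence $L\const B\simeq LE$.

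  The functor $\pi$ has the fully faithful right adjoint $B\mapsto(B,L\const B)$. A map in $\cT$ is $\infty$-connected if and only if both its components are. This happens if and only if its first component is an equivalence, since the second component is then inverted by $L$. So $\pi$ is the hypercompletion. For non-contractible $Y$ as in \cref{thm:main}, the object $(1,G(Y))$ is $\infty$-connected and not terminal.

  Now let $T=(B,E)$. Slicing and forming spectra both preserve the above pullback, so
  \[
    \Sp(\cT_{/T})\simeq\Sp(\cS_{/B})\times_{\Sp(\cE^\hyp_{/LE})}\Sp(\cE_{/E}).
  \]
  The functor $\cE_{/E}\to\cE^\hyp_{/LE}$ is a left exact reflection whose unit is $\infty$-connected. Applied levelwise, it induces a reflection $\Sp(\cE_{/E})\to\Sp(\cE^\hyp_{/LE})$ whose unit has $\infty$-connected fiber. This fiber is zero by \cref{thm:main}, so the induced reflection is an equivalence. Its base change $\Sp(\cT_{/T})\to\Sp(\cS_{/B})$ is then an equivalence too.
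\end{proof}

For the consequence in type theory, we assume enough inaccessible cardinals to interpret the universes.

\begin{corollary}\label{cor:hott}
  Whitehead's principle is not provable in homotopy type theory from the law of excluded middle, the axiom of choice, and the statement that every type $F_i$ in a spectrum is the limit of its truncations. In particular, it does not follow from the statement that $\infty$-connected spectra are trivial.
\end{corollary}

\begin{proof}
  Interpret the type theory in $\cT$~\citep{shulman}. Whitehead's principle fails there. The other statements are propositions, so it suffices to check them in each slice $\cT_{/T}$. Put $B=\pi T$.

  Excluded middle and the axiom of choice, as in \citet[Secs.~3.4 and 3.8]{hottbook}, concern only propositions and sets. The sets in $\cT_{/T}$ form the same $1$-topos as those in $\cS_{/B}$, namely the set-valued functors on the fundamental groupoid of $B$. This $1$-topos is Boolean and satisfies the internal axiom of choice.

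  The equivalence $\Sp(\cT_{/T})\simeq\Fun(B,\Sp)$ preserves truncations, being induced by $\pi$. So every spectrum in $\cT_{/T}$ is the limit of its Postnikov tower. The functors $F\mapsto F_i$ preserve limits and take Postnikov towers to Postnikov towers, up to reindexing.
\end{proof}

\section{Weak infinite-dimensionality and property C}\label{sec:dimension}

There are two classical ways to say that a space is not far from being finite-dimensional. A closed set $M\subseteq X$ \defemph{separates} two closed sets $A$ and $B$ if $X\setminus M$ is the disjoint union of an open set containing $A$ and an open set containing $B$.

\begin{definition}
  A compactum $X$ is \defemph{weakly infinite-dimensional} if, for every sequence $(A_i,B_i)_{i\ge1}$ of pairs of disjoint closed sets, there are closed sets $M_i$ separating $A_i$ and $B_i$ with $\bigcap_iM_i=\emptyset$.

  It has \defemph{property C} if, for every sequence $(\cU_n)_{n\ge0}$ of open covers, there are families $\cV_n$ of pairwise disjoint open sets such that each member of $\cV_n$ is contained in a member of $\cU_n$, and $\bigcup_n\cV_n$ covers $X$.
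\end{definition}

Property C implies weak infinite-dimensionality~\citep{AG}. We show that the converse fails, by deriving the weaker property from stable information and excluding the stronger one by unstable information.

\begin{proposition}\label{prop:wid}
  A compactum $X$ of finite stable dimension is weakly infinite-dimensional.
\end{proposition}

\begin{proof}
  Let $X$ have stable dimension at most $d$, and put $I=[-1,1]$. Given the pairs $(A_i,B_i)$, choose maps $f_i:X\to I$ equal to $-1$ on $A_i$ and to $1$ on $B_i$. Put $f^m=(f_1,\dots,f_m)$ and $C_m=(f^m)^{-1}(\partial I^m)$, and let
  \[
    \varphi_m:X/C_m\to I^m/\partial I^m
  \]
  be the induced pointed map. By \cref{lem:vanishing}, $\varphi_{d+1}$ becomes null-homotopic in $QS^{d+1}$. By compactness, $\Sigma^k\varphi_{d+1}$ is null-homotopic for some $k$. Put $m=d+1+k$. Then $\varphi_m$ is the composite of $\Sigma^k\varphi_{d+1}$ with the map
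  \[
    X/C_m\to (X/C_{d+1})\wedge(I^k/\partial I^k),\qquad x\mapsto(x,f_{d+2}(x),\dots,f_m(x)).
  \]
  So $\varphi_m$ is null-homotopic as a pointed map.

  Identify $I^m/\partial I^m$ with the unit sphere $S^m\subseteq\mathbb R^{m+1}$ by means of
  \[
    q(t)=\bigl(\sin(\pi\|t\|_\infty)\,t/\|t\|_2,\ -\cos(\pi\|t\|_\infty)\bigr).
  \]
  This map sends $0$ to the south pole and $\partial I^m$ to the north pole. Say that $h:X\to S^m$ is \emph{$i$-admissible} if its $i$th coordinate satisfies $h_i\le0$ on $A_i$ and $h_i\ge0$ on $B_i$.

  Consider the homotopy $q(\lambda f^m)$, $0\le\lambda\le1$, followed by the null-homotopy of $\varphi_m$. Together these form a homotopy $H:X\times I\to S^m$ from the constant map at the south pole to the constant map at the north pole. Every stage is $i$-admissible for all $i\le m$. In the first part this follows from the formula for $q$. In the second part it holds because $A_i\cup B_i\subseteq C_m$ stays at the north pole. Consequently
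  \[
    h(x)=H(x,f_{m+1}(x))
  \]
  is $i$-admissible for all $i\le m+1$.

  For small $\varepsilon>0$, the map $h+\varepsilon f^{m+1}:X\to\mathbb R^{m+1}$ has no zeros. Its $i$th coordinate is negative on $A_i$ and positive on $B_i$. The zero sets of the coordinates are thus separators $M_1,\dots,M_{m+1}$ with empty intersection. The remaining $M_i$ can be chosen arbitrarily.
\end{proof}

The next proposition expresses in terms of sheaves the usual selection argument for property~C, as in \citet{Ancel} and \citet{Uspenskij}.

\begin{proposition}\label{prop:C}
  If a compactum $X$ has property C, then every $\infty$-connected sheaf $Z$ on $X$ has a global section.
\end{proposition}

\begin{proof}
  We construct finite families $J_0,J_1,\dots$ of closed subsets of $X$, the interiors of each family covering $X$. Regard each $J_n$ as a discrete set, and let $N_n$ be the join $J_0*\dots*J_n$. Let $E_n\subseteq X\times N_n$ be the closed set of those $(x,y)$ for which $x\in K$ for every vertex $K$ of the smallest simplex containing $y$. Along with $J_n$ we construct a section $s_n$ over $E_n$ of the pullback of $Z$. We start with $E_{-1}=\emptyset$.

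  Suppose $s_{n-1}$ is given over $E=E_{n-1}$. Let $E^+\subseteq X\times(N_{n-1}*\{v\})$ be the fiberwise cone on $E$, including all of $X\times\{v\}$. For closed $K\subseteq X$, write $E^+_K$ for its part over $K$. The stalks of $Z$ are contractible, so the pullback of $Z$ is terminal on $E^+_{\{x\}}$ and on $E\cap E^+_{\{x\}}$, for every $x\in X$. By \ref{F3}, $s_{n-1}$ extends to $E\cup E^+_{\{x\}}$. This set is the directed intersection of the sets $E\cup E^+_K$, for $K$ a closed neighborhood of $x$. By \ref{F3} again, $s_{n-1}$ extends to one of them.

  Let $J_n$ consist of finitely many of these neighborhoods whose interiors cover $X$. Then $E_n$ is the union of $E$ and one copy of $E^+_K$ for each $K\in J_n$, and distinct copies meet only inside $E$. So the extensions glue to a section $s_n$.

  Now apply property C to the covers by the interiors of the members of $J_n$. By compactness, finitely many members $V$ of $\cV_0,\dots,\cV_n$ cover $X$, for some $n$. For each such $V\in\cV_i$ choose $K(V)\in J_i$ containing it, and choose a partition of unity $(\phi_V)$ subordinate to these sets. Each point lies in at most one member of each $\cV_i$, so
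  \[
    x\mapsto\Bigl(x,\sum\nolimits_V\phi_V(x)\,K(V)\Bigr)
  \]
  is a continuous section of $E_n\to X$. Pulling $s_n$ back along it gives a global section of $Z$.
\end{proof}

\begin{theorem}\label{thm:dimension}
  The compactum $X$ of \cref{prop:compactum} has infinite covering dimension and stable dimension two. It is weakly infinite-dimensional and does not have property~C.
\end{theorem}

\begin{proof}
  Apply \cref{prop:compactum} to the identity and the constant map of a Moore space. It follows that $X$ has an essential map to an $n$-connected complex for every $n$. So its covering dimension is infinite. If its stable dimension were at most $1$, then \cref{prop:bound} would give $H^2(X,A;\ZZ)=0$ for all closed $A$. Every map $A\to S^1$ would then extend over $X$, forcing $\dim X\le1$.

  By \cref{prop:wid}, $X$ is weakly infinite-dimensional. By \cref{thm:main}, some $\infty$-connected sheaf on $X$ has two non-homotopic global sections. The sheaf of paths between them is $\infty$-connected and has no global section. So $X$ does not have property~C, by \cref{prop:C}.
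\end{proof}

\section{Discussion and related work}\label{sec:related}

The first infinite-dimensional compactum of finite integral cohomological dimension is due to \citet{Dra88}. Its dimension is detected by $K$-theory, which is a stable invariant. \citet{DW} used Miller's theorem to lower the cohomological dimension to two, and \citet{Levin} gave a general and simpler form of their construction. \Cref{sec:compactum} follows this method, and \cref{prop:miller} is due to \citet{McGibbon}. What is new here is their combination and its consequences in \cref{sec:main,sec:dimension}. The faithfulness in \cref{thm:main} parallels the theorem of \citet{Neisendorfer} that a $2$-connected finite complex can be recovered, after $p$-completion, from any of its connected covers. The sheaf $G(Y)$ plays the part of an $\infty$-connected cover of $Y$.

Dimension with respect to a generalized cohomology theory, including stable cohomotopy, was studied by \citet{Dra90}. We believe that \cref{prop:wid} is known in that subject, and we make no claim to it. That an infinite-dimensional compactum of finite cohomological dimension cannot have property~C is a consequence of the work of \citet{Ancel}. A weakly infinite-dimensional compactum without property~C was once announced in a preprint of Borst. To our knowledge that preprint was never published, and the problem has continued to be regarded as open.

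\citet{CM} give criteria for the hypercompleteness of sheaves of spectra, under hypotheses on cohomological dimension. \Cref{thm:main} shows that the strongest conclusion of this kind, convergence of the Postnikov towers of all sheaves of spectra, does not imply the corresponding statement for sheaves of spaces, even on a compact metrizable space.

Finally, it is essential that we stabilize all the way. For finite $k$, a pointed $(k-1)$-connected object $B$ is trivial as soon as $\Sigma^k\Omega^kB$ is, because $\Omega^kB$ is a retract of $\Omega^k\Sigma^k\Omega^kB$. Likewise, Whitehead's principle for $k$-symmetric $\infty$-groups is equivalent to the full principle for every finite $k$. By \cref{cor:hott}, it becomes strictly weaker at $k=\infty$.

\end{document}
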